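\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[breaklinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\mw}{\mathcal{W}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\good}{\operatorname{Good}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cov}{\operatorname{Cov}}
\numberwithin{equation}{section}

\begin{document}
\title[Correlation length in lattice Yang--Mills theory]{Exponential divergence of the correlation length in four-dimensional lattice Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mass gap of infinite volume 4D lattice Yang--Mills theory with gauge group $SU(2)$ or $SU(3)$ is shown to be at most $e^{-c\beta}$ when the inverse coupling strength $\beta$ is large. Thus the correlation length grows at least exponentially in $\beta$, which is the order predicted by asymptotic freedom. Positivity of the gap is not proved.
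\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A lattice gauge theory can approximate a continuum theory only if its correlations extend over many lattice spacings. For non-Abelian Lie groups in dimension four, asymptotic freedom predicts that they extend over $e^{\mathrm{const}\cdot\beta}$ spacings, where $\beta$ is the inverse coupling strength. This prediction has two halves. One says that the correlation length is finite, which is the lattice mass gap problem. The other says that it is exponentially large, which is the reason for seeking the continuum limit at $\beta=\infty$. Finiteness and divergence are both posed as open problems in \cite[Section 5]{ch18}. We prove the exponential lower bound for $SU(2)$ and $SU(3)$.

Chatterjee \cite{ch20} computed Wilson loop expectations at weak coupling for the group $\zz_2$, and singled out $SU(2)$ and $SU(3)$ as the groups for which an understanding of this regime matters most. Finite groups are now well understood at weak coupling \cite{cao, flv, ac}, and their correlation length stays bounded. The group $U(1)$ has a massless phase \cite{guth, fs}. For non-Abelian Lie groups, a mass gap is known at strong coupling \cite{os, szz}. At weak coupling, the leading term of the free energy is known \cite{ch16}. The closest earlier work is Balaban's proof of ultraviolet stability \cite{b84, b85, b87, b89}. It concerns tori of bounded physical size, on which the effective coupling never becomes large. In infinite volume there are always scales that a weak coupling analysis cannot reach, and their influence has to be controlled in another way. We know of no earlier proof of an exponential lower bound on the infinite volume correlation length.

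\subsection{Main result}
Let $G=SU(N)$ with $N\in\{2,3\}$, let $\fg$ be its Lie algebra, and let $|\cdot|$ be the Hilbert--Schmidt norm. A configuration $U$ assigns an element of $G$ to each directed edge of $\zz^4$, with $U_{e^{-1}}=U_e^{-1}$. The ordered product along a path $\gamma$ is $U(\gamma)$, and the product around a plaquette $p$ is $U_p$. A \emph{Gibbs measure} is a solution of the DLR equations, relative to Haar measure, for the Wilson action
\[
\beta\sum_p \operatorname{Re}\operatorname{Tr}(1-U_p)=\frac{\beta}{2}\sum_p|U_p-1|^2 .
\]
Lattice distances are measured in the sup norm, and $\tau_x$ is translation by $x$.

\begin{thm}\label{main}
There is a constant $c>0$ such that the following holds for all sufficiently large $\beta$. For every translation invariant Gibbs measure $\mu$, there are an integer $L\ge e^{c\beta}$, a gauge invariant function $f$ of the edges of $[-2L,2L]^4$ with $0\le f\le1$, and a point $x$ with $|x|\ge 10L$, such that
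\[
\cov_\mu(f,f\circ\tau_x)\ge e^{-\beta}.
\]
\end{thm}

To interpret this, let $\mu$ be a limit of the theories on even cubic tori. Reflection positivity provides a Hilbert space of gauge invariant states, a vacuum vector and a transfer operator \cite{os}. The mass gap $m\ge0$ is defined by letting $e^{-m}$ be the norm of this operator on the orthogonal complement of the vacuum. Two gauge invariant functions that are bounded by $1$ and separated by a slab of width $r$ have covariance at most $e^{-mr}$. Theorem \ref{main} therefore gives $m\le\beta/(6L)$.

\begin{cor}
There is a constant $c>0$ such that, for large $\beta$, every such limit has mass gap at most $e^{-c\beta}$. That is, its correlation length $1/m$ is at least $e^{c\beta}$.
\end{cor}

The proof also gives information on Wilson loops. Block averaged Wilson loops of side $e^{c\beta}$ are close to the identity except with probability $e^{-c'\beta}$ (Theorem \ref{rare}).

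\subsection{Open problems}
We obtain no lower bound on $m$, and our constant $c$ is much smaller than the predicted one. The function $f$ is not a single plaquette. To deduce the formulation in \cite{ch18}, which uses plaquette correlations, one would need to know that the plaquette couples to the light states. Finally, $N\le3$ is needed only for Lemma \ref{alg}, and it would be interesting to remove this restriction.

\subsection{Organization of the paper}
Block averaged fields are defined in Section~\ref{blocksec}. In Section \ref{actsec} we construct effective actions for small block fields, for $c\beta$ steps. The averaging, the gauge fixing in Lemma \ref{lin} and the general plan of that section follow Balaban \cite{b84,b85,b87}, with a noisy block kernel as in \cite{bw}. None of his theorems is used, and a Langevin equation replaces the cluster expansion. Section \ref{compsec} compares the effective actions with an arbitrary Gibbs measure. The comparison shows that block curvature is nearly constant locally, but it cannot show that the constant is small, since the constant is set by larger scales. Section \ref{raresec} excludes a large constant by reflection positivity, so that no large field analysis is needed. Theorem \ref{main} is proved in Section \ref{proofsec}.

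\section{Block averaging}\label{blocksec}
Let $d$ be the discrete exterior derivative, $d^*$ its adjoint, and $\Delta=dd^*+d^*d$. Let $\mw$ be the group of signed permutations of the coordinates. We fix a large odd integer $b$. Until the end of Section \ref{powersec}, the constants $C,c$ do not depend on $b$, whereas $C_b,c_b$ may.

We will often use the axial gauge at a vertex $x$. It writes a $1$-form as $Y=d\lambda+Y'$, where $|\lambda(y)|\le4|y-x|\,\|Y\|_\infty$, and $Y'(e)$ is a signed sum of $dY$ over at most $C(1+|e-x|)$ plaquettes within distance $|e-x|+1$ of $x$. Similarly, if all plaquettes of $U$ in a cube of side $R$ are within $\eta$ of $1$, then a gauge transformation brings all its edges within $CR\eta$ of $1$.

\subsection{The block fields}
The block of $y\in\zz^4$ is the cube of $b^4$ vertices centered at $by$. Fix a smooth $\mw$-invariant function $\varphi\ge0$ supported in $[-\frac1{16},\frac1{16}]^4$, with $\varphi(0)=1$. Choose $z\in\zz^4$ with probability proportional to $\varphi(z/b)$, and then a uniformly random shortest path $\pi$ from $0$ to $z$. To an edge $c=(y,y')$ associate the random path that follows $by+\pi$, goes straight to $by'+z$, and returns to $by'$ along $by'+\pi$.

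If the expectation of $U(\text{path})$ lies within a fixed small distance of $G$, let $\bar U_c$ be the nearest point of $G$. Otherwise let $\bar U_c$ be the product along the segment from $by$ to $by'$. This map commutes with gauge transformations and with $\mw$. It is analytic near the identity configuration. If the plaquettes of $U$ in the four blocks of a coarse plaquette $p$ are within $\eta$ of $1$, then $|\bar U_p-1|\le C_b\eta$, by the axial gauge.

Numbers $\beta_0=\beta,\beta_1,\ldots$ in $[\beta/2,2\beta]$ will be chosen in Section \ref{actsec}. Draw $U^0$ from a Gibbs measure. Given $U^0,\ldots,U^k$, draw the edges of $U^{k+1}$ independently, with Haar densities proportional to
\begin{equation}\label{kernel}
\exp\bigl(-\tfrac12\beta_k|U^{k+1}_c-\overline{U^k}_c|^2\bigr).
\end{equation}
The normalizing constant does not depend on $U^k$. Let $\pp$ be the joint law. An edge $e$ of $U^k$ involves only edges of $U^0$, and auxiliary randomness, within distance $b^k$ of the segment $b^ke$.

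\subsection{The linearized theory}
For a $1$-form $A$, let $(PA)_c$ be the expected integral of $A$ along the straight part of the random path, and let $(\alpha A)(y)$ be its expected integral along $by+\pi$. The linearization of the block map is $\bar P=P-d\alpha$. Put
\[
P_0\lambda(y)=\ee\lambda(by+z),\qquad I\lambda(x)=\sum_y\varphi(x/b-y)\lambda(y).
\]
Then $Pd=dP_0$, $\bar PdI=d$, and $P_0I$ is a positive scalar. Define $Q_0=d^*d$ and
\begin{equation}\label{qdef}
\ip{B,Q_{k+1}B}=\inf_A\bigl(\ip{A,Q_kA}+\|B-PA\|_2^2\bigr).
\end{equation}
Each $Q_k$ annihilates gradients. So the identities above show that replacing $P$ by $\bar P$ does not change the infimum.

Choose a spanning tree of one block and repeat it in all blocks. The letter $\xi$ always denotes a $1$-form that vanishes on these trees.

\begin{lmm}\label{lin}
There is a constant $\kappa_1>0$ such that the following hold for all large $b$ and all $k$.
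\begin{enumerate}
\item[(i)] $c\,d^*d\le Q_k\le C\,d^*d$, and $|Q_k(e,e')|\le Ce^{-\kappa_1|e-e'|}$.
\item[(ii)] There is a linear map $H=H_k$, commuting with coarse translations and with $\mw$, such that $HB$ minimizes $\ip{A,Q_kA}+\|B-\bar PA\|_2^2$. It satisfies $|H(e,c)|\le b^2e^{-\kappa_1|e-bc|/b}$ and $\|H\|_{\infty\to\infty}\le\frac12$. Each column $X$ of $H$ satisfies
\[
\|dX\|_2\le C,\qquad \|X\|_\infty+\|\Delta X\|_2\le b^{-0.9},\qquad\|X\|_2\le b^{1.1}.
\]
\item[(iii)] The form $\xi$ is a finite range linear function of $(d\xi,\bar P\xi)$. The restriction $M$ of the quadratic form $Q_k+\bar P^*\bar P$ to such forms satisfies $M\ge c_b$ and $|M^{-1}(e,e')|\le C_be^{-\kappa_1|e-e'|/b}$.
\end{enumerate}
\end{lmm}

\begin{proof}
\emph{Ellipticity.} Fix a coarse momentum $q\in[-\pi,\pi]^4\setminus\{0\}$, and consider the fine momenta $\omega$ with $b\omega\equiv q$ modulo $2\pi$. Call $q/b$ the principal one. In unitary normalization, $P$ acts on the $j$th component as $b^{-1}\sum_\omega m_j(\omega)\hat A_j(\omega)$, and $P_0$ acts as $b^{-2}\sum_\omega m_0(\omega)\hat\lambda(\omega)$. Here $m_0$ is the characteristic function of $z$, and $m_j$ is that of $z+te_j$ with $t$ uniform in $\{0,\ldots,b-1\}$. Thus $|m_j|\le1$, $\sum_\omega|m_j|^2\le C$ and $|m_j(q/b)|\ge c$. We have $b^2\hat\Delta(q/b)\ge\hat\Delta(q)$, and $b^2\hat\Delta(\omega)\ge c$ at the other momenta. Hence
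\begin{equation}\label{pbounds}
PP^*\le Cb^{-2},\qquad P\Delta^{-1}P^*\le\Delta^{-1}+C .
\end{equation}
Taking Legendre transforms in \eqref{qdef} gives $Q_{k+1}^{-1}=1+PQ_k^{-1}P^*$ on divergence free forms. By \eqref{pbounds} and induction, $Q_k^{-1}\le\Delta^{-1}+C$ for large $b$. For $k\ge1$ we also have $Q_k^{-1}\ge1+P^k\Delta^{-1}P^{*k}$. Since $b^{-k}P^k$ averages over distances at most $2b^k$, the principal momentum contributes at least $c|q|^{-2}$ to the last term when $|q|\le c$. This proves the first part of (i).

\emph{Gauge fixing.} Let $\Pi$ be the orthogonal projection onto $\ker P_0$, which acts block by block. Let
\[
\mathcal L=Q_k+d\Pi d^*+P^*P,\qquad \sigma^2=\ip{A,\mathcal LA}.
\]
We claim that $\mathcal L\ge c(\Delta+b^{-2})$. Work at a fixed $q$, and write $(1-\Pi)d^*A=P_0^*\psi$. Then
\[
PA=P\Delta^{-1}(d^*dA+d\Pi d^*A)+dP_0\Delta^{-1}P_0^*\psi .
\]
By \eqref{pbounds}, the first term has norm at most $C\sigma/|q|$. The second has norm at least $cb^{-2}|\psi|/|q|$. So $\|P_0^*\psi\|\le C\sigma$, and therefore $\ip{A,\Delta A}\le C\sigma^2$. This bounds the nonprincipal part of $b^{-1}A$ by $C\sigma$. The principal part is then bounded using $\|PA\|\le\sigma$. The claim follows.

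The operator $\Pi\Delta\Pi$ is invertible on $\ker P_0$, by the Poincar\'e inequality in each block. So adding a suitable $d\lambda$ with $P_0\lambda=0$ makes $\Pi d^*A=0$, and it changes neither $dA$ nor $PA$. Consequently $\mathcal L^{-1}P^*B$ is a minimizer in \eqref{qdef}, it is annihilated by $\Pi d^*$, and $Q_{k+1}=1-P\mathcal L^{-1}P^*$.

\emph{Decay.} We use the Combes--Thomas method and induction on $k$. By ellipticity, the symbol $\hat Q_k$ vanishes to first order at $0$ and its Hessian there is bounded by $C$. The decay of $Q_k$ then gives, for $|\zeta|\le\kappa_1$,
\[
|\hat Q_k(\omega+i\zeta/b)-\hat Q_k(\omega)|\le(C|\zeta|+C'/b)(|\omega|^2+b^{-2}),
\]
where only $C'$ depends on the constants in the decay bound. Conjugation by $e^{\zeta\cdot x/b}$ changes $\Pi$ by at most $C|\zeta|$, and changes $d$ and $P$ by at most $C|\zeta|/b$. Choose $\kappa_1$ small and then $b$ large. The conjugate of $\mathcal L$ then has real part at least $c(\Delta+b^{-2})$, so its inverse has norm at most $Cb^2$. The conjugate of $Q_{k+1}$ has norm at most $C$, independently of $C'$. This closes the induction and proves (i).

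\emph{The minimizer.} Put $H=(1+dI\alpha)\mathcal L^{-1}P^*$. This is a minimizer because $\bar P(1+dI\alpha)=P$, and its decay follows from the last paragraph. Let $X_0$ be a column of $\mathcal L^{-1}P^*$. By the claim, $\|X_0\|_2\le Cb$ and $\|dX_0\|_2+\|d^*X_0\|_2\le C$. The Euler--Lagrange equation gives $\|Q_kX_0\|_2\le C/b$, so $\|d^*dX_0\|_2\le C/b$. Since $d^*X_0$ is a multiple of the smooth bump in each block, also $\|dd^*X_0\|_2\le C/b$. The Cauchy--Schwarz inequality in momentum space gives
\[
\|X_0\|_\infty\le C\sqrt{\log b}\,\|(\Delta+b^{-2})X_0\|_2\le C\sqrt{\log b}/b.
\]
Together with the decay, this gives $\|\alpha X_0\|_2\le C(\log b)^3$. The $j$th differences of the bump are $O(b^{-j})$, so the bounds on $X$ follow. The sup bound and the decay give $\|H\|_{\infty\to\infty}\le Cb^{-0.9}(\log b)^4\le\frac12$.

\emph{Fluctuations.} Inside a block, $d\xi$ determines $\xi$. On the edges joining two blocks it determines $\xi$ up to one constant, which is fixed by $\bar P\xi$. This gives the first assertion of (iii), and $M\ge c_b$. The pair $(d\xi,\bar P\xi)$ under the Gaussian law with covariance $M^{-1}$ has the same law as $(dA,PA)$ under covariance $\mathcal L^{-1}$, since the two pairs range over the same space and have the same quadratic form. So $M^{-1}$ inherits the decay of $\mathcal L^{-1}$.
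\end{proof}

The operators $dH$ and $1-\bar PH$ annihilate gradients. Using the axial gauge, we get the following. If $|dB|\le t$ within distance $r$ of $y$, then at the block of $y$,
\begin{equation}\label{curv}
|dHB|+|B-\bar PHB|\le C_b\bigl(t+e^{-\kappa_1r/2}\|B\|_\infty\bigr).
\end{equation}

\section{Effective actions}\label{actsec}
In this section, forms at level $k\le\beta$ are $\fg$-valued and live on an auxiliary torus of side $b^{\lceil2\beta\rceil-k}$. The operators of Lemma \ref{lin} are periodized. A quantity is \emph{negligible} if it is exponentially small in $\beta$, uniformly in $k$.

\subsection{The renormalization step}
Put $\kappa=\kappa_1/400$. For a kernel $T$, let
\[
\|T\|=\max_{e_1}\sum_{e_2,\ldots,e_m}e^{\kappa\diam\{e_1,\ldots,e_m\}}|T(e_1,\ldots,e_m)| .
\]
For a translation invariant two-point kernel $E$ that is scalar on $\fg$, let $\hat E(\omega)$ be its symbol, computed with edges placed at their midpoints and with the kernel cut off at distance $\beta$. Let $z(E)$ be the coefficient of $\omega_2^2$ in $\hat E_{11}$. Then $|z(E)|\le C\|E\|$ and $z(Q_k)\ge c$. For $e=(x,y)$, the infinitesimal gauge transformation is
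\[
D_\lambda(A)_e=\frac{d}{dt}\Big|_{t=0}\log\bigl(e^{t\lambda(x)}e^{A_e}e^{-t\lambda(y)}\bigr).
\]
It is analytic in $A_e$, and $D_\lambda(0)=-d\lambda$.

The action at level $k$ will be $\beta_ks_k$, where
\[
s_k(A)=\tfrac12\ip{A,Q_kA}+R_k(A),\qquad\|A\|_\infty\le a,
\]
and $a$ is a small constant. We start from $s_0(A)=\frac12\sum_p|(e^A)_p-1|^2$. Given $s_k$ and $\beta_k$, write $A=HB+\xi$ with $\|B\|_\infty\le a$ and $\|\xi\|_\infty\le a/2$. Define $\Psi$ and $\Omega_0$ by
\begin{align*}
\Psi(B,\xi)&=s_k(A)+\frac12\sum_c\bigl|e^{B_c}-\overline{e^A}_c\bigr|^2-\frac1{\beta_k}\sum_{e\notin\text{trees}}\log J(A_e)\\
&=\tfrac12\ip{B,Q_{k+1}B}+\tfrac12\ip{\xi,M\xi}+\Omega_0(B,\xi),
\end{align*}
where $J$ is the Haar density in exponential coordinates, with $J(0)=1$. Let $\chi:\fg\to\fg$ be a smooth radial map that is the identity on $\{|\xi|\le a/4\}$, takes values in $\{|\xi|\le a/2\}$, and has $j$th derivatives $O(a^{1-j})$. Apply it edge by edge and put $\Omega(B,\xi)=\Omega_0(B,\chi\xi)$. Let $\tilde\Psi$ be $\Psi$ with $\Omega_0$ replaced by $\Omega$. It is defined for all $\xi$. Put
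\begin{equation}\label{step}
\tilde s(B)=-\frac1{\beta_k}\log\int e^{-\beta_k\tilde\Psi(B,\xi)}\,d\xi .
\end{equation}
Let $\beta_{k+1}s_{k+1}$ be the average of $\beta_k\tilde s$ over $\mw$, with $\beta_{k+1}$ chosen so that $z(\nabla^2R_{k+1}(0))=0$.

Each $R_k$ is invariant under translations, $\mw$ and constant gauge transformations. Since $\fg$ is simple, $\nabla R_k(0)=0$ and $\nabla^2R_k(0)$ is scalar on $\fg$.

\begin{thm}\label{rg}
One can choose, in this order, $b$ large, $K$ large, $a$ small, $K'$ large and $c_0>0$ small so that the following holds. For large $\beta$ and $k\le c_0\beta$, we have $\beta_k\in[\beta/2,2\beta]$ and
\begin{equation}\label{ind}
\begin{gathered}
\|\nabla^2R_k(0)\|\le K'/\beta,\qquad\|\nabla^3R_k(0)\|\le K,\\
\|\nabla^4R_k(0)\|\le a^{-2/3},\qquad\sup_A\|\nabla^5R_k(A)\|\le a^{-4/3}.
\end{gathered}
\end{equation}
Moreover, there is a negligible $\delta_k$ such that for all $A$ and $\lambda$,
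\begin{equation}\label{ward}
|\ip{\nabla s_k(A),D_\lambda(A)}|\le\delta_k\|\lambda\|_1 .
\end{equation}
\end{thm}

These statements hold for $k=0$, with $\delta_0=0$. In the rest of the section we assume them for $k$ and prove them for $k+1$.

\subsection{Power counting}\label{powersec}
Write $T\circ H$ for $T$ with $H$ applied in every argument.

\begin{lmm}\label{power}
Let $T=\nabla^mR_k(0)$ with $m\in\{2,3,4\}$, or $T=\nabla^5R_k(A)$ with $m=5$. For large $\beta$,
\[
\|T\circ H\|\le Cb^{-1/3}\|T\|+C_b\epsilon_m,\qquad(\epsilon_2,\epsilon_3,\epsilon_4,\epsilon_5)=(\beta^{-2},1,K,0).
\]
\end{lmm}

\begin{proof}
Let $X_1,\ldots,X_m$ be the columns of $H$ at coarse edges $c_1,\ldots,c_m$, multiplied by unit vectors of $\fg$. The decay of $H$ gives
\[
|T(X_1,\ldots,X_m)|\le Cb^{14}\|T\|e^{-\kappa_1\diam\{c_i\}/2}.
\]
We will show that also
\begin{equation}\label{gain}
|T(X_1,\ldots,X_m)|\le Cb^{-1/2}\|T\|+C_b\epsilon_m .
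\end{equation}
The lemma follows by taking the geometric mean of the two bounds with weights $1/100$ and $99/100$, applying Young's inequality and summing.

For $m=5$, H\"older's inequality bounds the left side of \eqref{gain} by $C\|T\|\prod_i\|X_i\|_5$. This suffices, since $\|X_i\|_5^5\le\|X_i\|_\infty^3\|X_i\|_2^2\le b^{-1/2}$.

For $m\le4$ we use \eqref{ward}. The function inside the absolute value there has fourth derivatives $O(\|\lambda\|_1)$ in directions of unit sup norm. By one-variable interpolation, its derivatives at $0$ of order at most three are $O(\delta_k^{1/4}\|\lambda\|_1)$. The derivative of order $m-1$ consists of $-\nabla^ms_k(0)(d\lambda,\cdots)$ and of local contractions of $\lambda$ with $\nabla^js_k(0)$ for $2\le j<m$.

Let $m\in\{3,4\}$, fix an edge $e$, and let $\mathbf 1_e$ be a unit form supported at $e$. Suppose that $\lambda,Y_3,\ldots,Y_m$ are bounded by $C(1+\dist(\cdot,e))$. Cutting them off at distance $\beta$ from $e$ causes a negligible error. So the last paragraph gives
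\[
|T(\mathbf 1_e,d\lambda,Y_3,\ldots,Y_m)|\le C\epsilon_m .
\]
Hence in $T(\mathbf 1_e,X_2,\ldots,X_m)$ we may replace $X_2,\ldots,X_m$, one at a time, by their axial gauge versions at $e$. The result is
\[
|T(\mathbf 1_e,X_2,\ldots,X_m)|\le C\epsilon_m+C\|T\|\sum_{r\ge0}e^{-\kappa r}\prod_{i=2}^m\ \sum_{|p-e|\le r+2}|dX_i(p)| .
\]
Multiply by $|X_1(e)|$ and sum over $e$. There are at least two factors in the product, so the total is at most
\[
C_b\epsilon_m+C\|T\|\,\|X_1\|_\infty\prod_{i\ge2}\|dX_i\|_2 .
\]
This proves \eqref{gain}.

Let $m=2$. By $\mw$-invariance and $z(T)=0$,
\[
\hat T_{ij}(\omega)=\delta_{ij}(z_0+z_1\omega_i^2)+z_2\omega_i\omega_j+O(\|T\||\omega|^4).
\]
By the differentiated form of \eqref{ward}, the function $\sum_j\hat T_{ij}(\omega)\sin(\omega_j/2)$ and its first three derivatives are negligible. So $z_0,z_1,z_2$ are negligible. Up to a negligible error, $|T(X_1,X_2)|\le C\|T\|\,\|\Delta X_1\|_2\|\Delta X_2\|_2$. This proves \eqref{gain}.
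\end{proof}

\subsection{The fluctuation integral}
From now on $C$ may depend on $b$ and $K$, and $C_a$ may also depend on $a$. The constants $C_b$ still depend on $b$ alone.

\begin{proof}[Proof of Theorem \ref{rg}]
For kernels with both fine and coarse arguments, place the coarse edge $c$ at $bc$. Let $\|\cdot\|_{(i)}$ be the norm above with weight $e^{i\kappa\diam/b}$, for $i=1,2$. These norms are submultiplicative under contraction. By \eqref{ind} and Taylor's formula, for large $\beta$,
\begin{equation}\label{omega}
\|\nabla^j\Omega\|_{(2)}\le Ca^{3-j},\qquad1\le j\le5,
\end{equation}
uniformly in $(B,\xi)$. For small $a$, the Hessian of $\tilde\Psi$ in $\xi$ is therefore at least $c_b/2$. Let $\ee_B$ denote expectation under the law proportional to $e^{-\beta_k\tilde\Psi}$. By the Bakry--\'Emery criterion \cite{ledoux}, each $\xi_e$ is sub-Gaussian about its mean, with variance parameter $C/\beta$. Integration by parts gives $M\ee_B\xi=-\ee_B\nabla_\xi\Omega$, so $|\ee_B\xi_e|\le Ca^2$. Hence, with $c$ depending on $a$,
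\begin{equation}\label{tail}
\ee_B\bigl[(1+|\xi_e|)1_{\{|\xi_e|>a/4\}}\bigr]\le Ce^{-c\beta}.
\end{equation}

\emph{Derivatives of order three to five.} Let $\zeta_t$ be the stationary Ornstein--Uhlenbeck process with unit rate and covariance $(\beta_kM)^{-1}$. The equation
\begin{equation}\label{lang}
\xi_t=\zeta_t-\int_{-\infty}^te^{-(t-t')}M^{-1}\nabla_\xi\Omega(B,\xi_{t'})\,dt'
\end{equation}
is a contraction for $\xi-\zeta$ in the sup norm, by \eqref{omega}. Its solution is smooth in $B$. It is the stationary Langevin process for $\beta_k\tilde\Psi$ with mobility $(\beta_kM)^{-1}$, so $\xi_0$ has the law just described. Writing $\tilde s=\frac12\ip{B,Q_{k+1}B}+\tilde R$, we get
\begin{equation}\label{grad}
\nabla\tilde R(B)=\ee\bigl[(\nabla_B\Omega)(B,\xi_0(B))\bigr].
\end{equation}
Differentiate \eqref{lang} $j$ times in $B$. The term on the right containing the $j$th derivative of $\xi$ has coefficient $O(a)$ and can be absorbed. By induction on $j$ and \eqref{omega}, almost surely
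\[
\|\nabla_B^j\xi_t\|_{(1)}\le Ca^{2-j},\qquad1\le j\le4,
\]
where the fine edge is the first argument. Now differentiate \eqref{grad} $m-1$ times. Every term containing a derivative of $\xi_0$ has norm at most $Ca^{4-m}$. For $m\ge3$, the remaining term is $\ee[\nabla^mR_k(HB+\chi\xi_0)]\circ H$, plus a contribution of norm at most $C_b$ from the other two parts of $\Psi$.

At $B=0$, replacing $\chi\xi_0$ by $0$ costs $Ca^{1/3}$ if $m=3$ and $Ca^{-1/3}$ if $m=4$. With Lemma \ref{power} and large $b$, we obtain
\begin{gather*}
\|\nabla^3\tilde R(0)\|\le\tfrac14K+C_b+Ca^{1/3},\qquad
\|\nabla^4\tilde R(0)\|\le\tfrac14a^{-2/3}+Ca^{-1/3},\\
\sup_B\|\nabla^5\tilde R(B)\|\le\tfrac14a^{-4/3}+Ca^{-1}.
\end{gather*}
For $K$ large and then $a$ small, these are at most half the bounds in \eqref{ind}.

\emph{The second derivative.} At $B=0$ we have $\ee\xi_t=0$, by invariance under constant gauge transformations. So the variables
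\[
u_x(t)=\max_ee^{-\kappa|e-x|/(2b)}|\xi_t(e)|
\]
satisfy $\ee u_x(t)^2\le C/\beta$. By \eqref{grad},
\[
\nabla^2\tilde R(0)=\ee\,\Omega_{BB}(0,\xi_0)+\ee\,\Omega_{B\xi}(0,\xi_0)\nabla_B\xi_0 .
\]
Expand the first term to second order in $\xi_0$. The constant term is $\nabla^2R_k(0)\circ H+O(1/\beta)$. The linear term has mean zero. The weighted row of the remainder at $c$ sums to at most $C_au_{bc}(0)^2$. Here the spare weight in $\|\cdot\|_{(2)}$ pays for the weight in $u$.

Likewise, the row of $\nabla^2\Omega(0,\xi_t)$ at $x$ sums to at most $C(u_x(t)+K'/\beta)$. By \eqref{lang}, the row of $\nabla_B\xi_0$ at $x$ is bounded by a time average of the same quantity. The Cauchy--Schwarz inequality now bounds the second term by $C(1/\beta+K'^2/\beta^2)$. By Lemma \ref{power}, for large $\beta$,
\[
\|\nabla^2\tilde R(0)\|\le(C_*b^{-1/3}K'+C_a)/\beta,
\]
with $C_*$ independent of $b$.

Average $\tilde R$ over $\mw$, and put $z_*=z(\nabla^2\tilde R(0))/z(Q_{k+1})$. Then
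\[
\beta_{k+1}=(1+z_*)\beta_k,\qquad R_{k+1}=\frac{\tilde R-\frac12z_*\ip{B,Q_{k+1}B}}{1+z_*}.
\]
This multiplies the last bound by a constant independent of $b$. So \eqref{ind} holds at level $k+1$ if $b$ and $K'$ are large. Also $|\beta_{k+1}-\beta_k|\le CK'$, so $\beta_k$ stays in $[\beta/2,2\beta]$ for $c_0\beta$ steps.

\emph{Gauge invariance.} Let $\lambda'$ be supported at one coarse vertex $y$, with $|\lambda'(y)|=1$. Define $\lambda$ to agree with $\lambda'$ at the block centers and to satisfy $D_\lambda(HB)=HD_{\lambda'}(B)$ on the trees. This determines $\lambda$ edge by edge, and $|\lambda(x)|\le Ce^{-\kappa_1|x-by|/b}$. Put
\[
Z(\xi)=D_\lambda(HB+\xi)-HD_{\lambda'}(B).
\]
This vector field vanishes on the trees, and $Z_e$ depends only on $\xi_e$. The kernel \eqref{kernel} and Haar measure are gauge invariant. Therefore
\begin{equation}\label{ward2}
D_{\lambda'}(B)\cdot\nabla_B\Psi+Z\cdot\nabla_\xi\Psi-\beta_k^{-1}\operatorname{div}Z=\ip{\nabla s_k(A),D_\lambda(A)}.
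\end{equation}
Replace $\Psi$ by $\tilde\Psi$ and $Z$ by $Z\circ\chi$ on the left. By integration by parts, the new expression has $\ee_B$-expectation $\ip{\nabla\tilde s(B),D_{\lambda'}(B)}$. It differs from the value of \eqref{ward2} at $\chi\xi$ by at most
\[
C\sum_ee^{-\kappa|e-by|/b}(1+|\xi_e|)1_{\{|\xi_e|>a/4\}} .
\]
By \eqref{tail}, we can take $\delta_{k+1}=C(\delta_k+e^{-c\beta})$. Thus $\delta_k\le e^{-c\beta/2}$ for all $k\le c_0\beta$, if $c_0$ is small.
\end{proof}

\section{Comparison with Gibbs measures}\label{compsec}
Let $0<\eta\le a^2$. For a cube $Y$, let $\good_k(Y)$ be the event that for every $j<k$,
\[
|U^j_p-1|\le\eta\ \text{ for }p\subseteq b^{k-j}Y,\qquad
|U^{j+1}_c-\overline{U^j}_c|\le\eta\ \text{ for }c\subseteq b^{k-j-1}Y .
\]
There is a constant $D$, independent of $\eta$, with the following property. If $k\ge1$ and $\good_k(Y)$ holds, then $|U^k_p-1|\le D\eta$ for all plaquettes of $Y$ away from its boundary.

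\subsection{Ratios of densities}
Let $\mu$ be any Gibbs measure. Condition on $U^0$ outside a box much larger than all the regions considered below, and keep only those edges of each $U^k$ that depend on the interior of this box alone. Then $U^k$ has a Haar density $\rho_k$. Let $\rho_k(\cdot\,;Y)$ be the density of its law restricted to $\good_k(Y)$. Both are invariant under gauge transformations in the regions considered. Write $X^{+r}$ for the $r$-neighborhood of a cube $X$. We omit integer parts.

\begin{thm}\label{comp}
If $a$ was chosen small enough, there are positive constants $\kappa_2,r_0,c_1$ such that the following holds for large $\beta$ and $k\le c_0\beta$. Let $X$ be a cube and $Y=X^{+r}$, where $r\ge r_0$ and $b^k\diam Y\le e^{c_1\beta}$. Let $U,U'$ agree outside $X$. Let $A,A'$ be forms on the auxiliary torus, bounded by $a$, that agree outside $X$ and satisfy $U=e^A$ and $U'=e^{A'}$ on $Y$. Then
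\[
\rho_k(U;Y)\,e^{\beta_ks_k(A)}\le\exp\bigl(\beta|X|e^{-\kappa_2r}+k\bigr)\,\rho_k(U')\,e^{\beta_ks_k(A')}.
\]
\end{thm}

\begin{proof}
For $k=0$ this is the DLR equation. Assume it for $k$, and take data $V,V',B,B'$ at level $k+1$. Let $X_1$ be the union of the blocks of $X^{+r/4}$, and let $Y_1=X_1^{+br/4}$.

Write $\rho_{k+1}(V;Y)$ and $\rho_{k+1}(V')$ as integrals over the field at level $k$, using \eqref{kernel}. The integrands are invariant under gauge transformations that are trivial at the block centers. So in the blocks of $X^{+3r/4}$ we may prescribe the tree edges, with no Jacobian. In the first integral set them equal to $e^{HB}$. In the second, set them equal to $e^{HB'}$ in $X_1$ and to $e^{HB}$ elsewhere. It suffices to compare the two integrals with all edges outside $X_1$ fixed at common values, for which the first integral is not zero.

Consider a configuration $U$ that contributes to the first integral. Its tree edges are within $Ca$ of $1$. Its plaquettes are within $\eta$ of $1$, and $|\bar U-V|\le\eta$. So near $Y_1$ we have $U=e^{HB+\xi}$ with $|\xi|\le Ca$. We now improve this bound. Since the plaquettes of $V$ are within $D\eta$ of $1$, we have $|dB|\le Ca^2$ in the interior of $Y$. Linearizing and using \eqref{curv} gives $|d\xi|+|\bar P\xi|\le Ca^2$, if $r_0$ is large. By Lemma \ref{lin}(iii), $|\xi|\le Ca^2\le a/4$ on $Y_1$. Extend $\xi$ by zero outside $Y_1$, and split it into its part $\xi_{\rm in}$ on $X_1$ and the fixed remainder $\xi_{\rm out}$.

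In the second integral, keep only the fields equal to $\exp(HB'+\xi'_{\rm in})$ on $X_1$ with $\|\xi'_{\rm in}\|_\infty\le a/4$. The induction hypothesis for $(X_1,Y_1)$ applies to every pair of fields taken from the two integrals. It lets us replace $\rho_k$ by $e^{-\beta_ks_k}$ in both. The kernel factors that do not involve $X_1$ are the same in both integrals and cancel. Outside $X_1$ the second field is $HB+\xi_{\rm out}$. Changing it to $HB'+\xi_{\rm out}$ changes the exponent by at most $C\beta|X|e^{-\kappa r/4}$. Hence the ratio of the two integrals is at most
\begin{equation}\label{ratio}
\exp\bigl(\beta|X_1|e^{-\kappa_2br/4}+k+C\beta|X|e^{-\kappa r/4}\bigr)\,
\frac{\mathcal Z(B)}{\mathcal Z(B')\,\nu_{B'}(\|\xi_{\rm in}\|_\infty\le a/4)} .
\end{equation}
Here $\mathcal Z(B)=\int e^{-\beta_k\tilde\Psi(B,\xi)}d\xi_{\rm in}$, and $\nu_B$ is the corresponding law of $\xi_{\rm in}$.

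Both $M$ and the Hessian of $\tilde\Psi$ in $\xi$ are uniformly positive and have exponentially decaying kernels. So there is a constant $\kappa'\in(0,\kappa/b)$ such that they stay uniformly positive and bounded after conjugation by any weight $w=e^{-\kappa'|\cdot-x|}$. In particular, the inverse of the restriction of $M$ to $X_1$ is bounded on $\ell^\infty$. As in \eqref{tail}, $\xi_{\rm in}$ then has mean $O(a^2)$ under $\nu_{B'}$. The probability in \eqref{ratio} is at least $1-C|X_1|e^{-c\beta}$, which exceeds $\frac12$ if $c_1$ is small.

It remains to compare $\mathcal Z$ with the full integral \eqref{step}. For an edge $c$ of $X$, their logarithmic derivatives in $B_c$ are $-\beta_k$ times the means of $\partial_{B_c}\tilde\Psi$ under $\nu_B$ and $\ee_B$. Run the ordinary Langevin dynamics in $X_1$ for two values of $\xi_{\rm out}$, with the same noise. The difference $v$ solves $\dot v_{\rm in}=-(\mathcal H_tv)_{\rm in}$, where $\mathcal H_t$ is an average of Hessians. With $w$ centered at $bc$, positivity gives
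\[
\limsup_{t\to\infty}\|wv_{\rm in}\|_2\le C\|wv_{\rm out}\|_2 .
\]
The function $\partial_{B_c}\tilde\Psi$ is Lipschitz in $\xi$ for the norm $\|w\cdot\|_2$. Average over the second boundary value, using $\ee_B|\xi_e|\le C$. It follows that the two means differ by at most $Ce^{-2\kappa_2r}$, for some $\kappa_2\le\kappa/8$ depending only on $\kappa'$. Integrating along the segment from $B$ to $B'$ gives
\[
\log\frac{\mathcal Z(B)}{\mathcal Z(B')}\le\beta_k(\tilde s(B')-\tilde s(B))+C\beta|X|e^{-2\kappa_2r}.
\]
Since $|X_1|\le b^4r^4|X|$, the errors add up to at most $\beta|X|e^{-\kappa_2r}+k+1$ for large $r_0$. The same argument applies to each image of the trees under $\mw$. Averaging the logarithms of these inequalities replaces $\beta_k\tilde s$ by $\beta_{k+1}s_{k+1}$.
\end{proof}

\subsection{Balanced loops}
For a loop $\gamma$, let $\ell_\gamma(A)$ be the line integral of $A$. Call $\gamma$ \emph{balanced} if $\ell_\gamma(A)=0$ whenever $dA$ is constant. For example, a loop that traverses a plaquette, moves to a translate of it, traverses that in the opposite sense, and returns the way it came, is balanced.

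The kernels $Q_k$ lie in a compact set $\mathcal K$, consisting of the translation invariant symmetric kernels that satisfy Lemma \ref{lin}(i).

\begin{lmm}\label{hb}
Given a balanced loop $\gamma$ and $\epsilon>0$, there is a finite family of finitely supported real $1$-forms with the following property. For every $Q\in\mathcal K$, some member $h$ satisfies
\[
|\ell_\gamma(A)-\ip{Qh,A}|\le\epsilon\|dA\|_\infty\quad\text{for all bounded }A .
\]
\end{lmm}

\begin{proof}
Every bounded closed $2$-form $F$ equals $dA$ for a form $A$ of linear growth. By the axial gauge, $\ell_\gamma(A)$ and $\ip{Qh,A}$ are weak-$*$ continuous functionals of $F$. Suppose that $\ip{Qh,A}=0$ for all finitely supported $h$. Then $QA=0$. By ellipticity, the Fourier transform of $F$ is supported at the origin. Since $F$ is bounded, it is constant, and so $\ell_\gamma(A)=0$. The Hahn--Banach theorem now provides an $h$ for this $Q$, with $\epsilon/2$ in place of $\epsilon$. The same $h$ works for nearby kernels, and $\mathcal K$ is compact.
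\end{proof}

Put $Y_\eta=[-\eta^{-1/4},\eta^{-1/4}]^4$, $\good_k=\good_k(Y_\eta)$ and $W^k_\gamma=|U^k(\gamma)-1|$.

\begin{lmm}\label{gauss}
Fix a balanced loop $\gamma$, a translate $\gamma'$ of it, and $t,\epsilon>0$. Let
\[
v=\ip{\ell_\gamma,Q_k^{-1}\ell_\gamma},\qquad w=\ip{\ell_\gamma,Q_k^{-1}\ell_{\gamma'}}.
\]
If $\eta$ is small, $\beta$ is large depending on $\eta$, and $1\le k\le\eta^3\beta$, then for every Gibbs measure,
\begin{equation}\label{upper}
\pp(W^k_\gamma\ge t\eta,\ \good_k)\le\exp\Bigl(-\beta_k\eta^2\Bigl(\frac{t^2}{2v}-\epsilon\Bigr)\Bigr).
\end{equation}
The right side is read as $0$ if $v=0$. If $v>0$ and $\pp(\good_k)\ge\frac34$, then also
\begin{equation}\label{lower}
\pp(W^k_\gamma\ge t\eta,\ W^k_{\gamma'}\ge t\eta)\ge\exp\Bigl(-\beta_k\eta^2\Bigl(\frac{t^2}{v+|w|}+\epsilon\Bigr)\Bigr).
\end{equation}
\end{lmm}

\begin{proof}
Let $Y$ be $Y_\eta$ with its boundary layer removed. On $\good_k$, there is a gauge in which $U^k=e^A$ on $Y$ with $|A|\le C\eta^{3/4}$. A uniformly random gauge transformation achieves such a bound with probability at least $c(\eta)>0$. So we may impose this bound on any gauge invariant subevent of $\good_k$, at the cost of a factor independent of $\beta$. Then $|dA|\le C\eta$ on $Y$, and $W^k_\gamma=|\ell_\gamma(A)|+O(\eta^{3/2})$. This settles the case $\ell_\gamma=0$. Otherwise $v$ is bounded above and below uniformly in $k$.

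Take $h$ from Lemma \ref{hb} with a small parameter $\epsilon'$, and let $h'$ be the corresponding translate. Since $\|dA\|_\infty\le C\ip{A,Q_kA}^{1/2}$, the forms $h$ and $Q_k^{-1}\ell_\gamma$ differ by $O(\epsilon')$ in the energy norm. Thus $\ip{h,Q_kh}$ and $\ell_\gamma(h)$ equal $v+O(\epsilon')$. Likewise $\ip{h,Q_kh'}$, $\ell_\gamma(h')$ and $\ell_{\gamma'}(h)$ equal $w+O(\epsilon')$.

Pull $A$ back by the nearest point map onto $Y$. This extension has $|dA|\le C\eta$ everywhere, so $\ip{Q_kh,A}=\ell_\gamma(A)+O(\epsilon'\eta)$. By exponential decay the same holds, for small $\eta$, when $A$ is extended by zero to the auxiliary torus.

Now shift $A$ by a linear combination $g$ of $h$ and $h'$ with coefficients in $\fg$ of size $O(\eta)$. By \eqref{ind}, for large $\beta$,
\[
s_k(A+g)-s_k(A)=\ip{Q_kg,A}+\tfrac12\ip{g,Q_kg}+O(\eta^{5/2}).
\]
The shift changes the Haar density by a bounded factor. The error in Theorem \ref{comp} is at most $C\beta\exp(-c\eta^{-1/4})+\eta^3\beta$. All these errors in the exponent are below $\epsilon'\beta_k\eta^2$ when $\eta$ is small and $\beta$ is large.

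If $W^k_\gamma\ge t\eta$, then $\ip{u,\ell_\gamma(A)}\ge(t-\epsilon')\eta$ for some $u$ in a fixed finite set of unit vectors of $\fg$. For each such $u$, the shift $g=-(t\eta/v)hu$ lowers $s_k$ by at least $\eta^2(t^2/(2v)-O(\epsilon'))$. The shifted event has probability at most $1$. So Theorem \ref{comp} gives \eqref{upper}.

By \eqref{upper} with $\epsilon'$ in place of $t$, there is probability at least $\frac12$ that $\good_k$ holds and both $W^k_\gamma$ and $W^k_{\gamma'}$ are at most $\epsilon'\eta$. Shift this event by
\[
g=\frac{(t+\sqrt{\epsilon'})\eta}{v+|w|}\,(h\pm h')u,
\]
where $u$ is a fixed unit vector and the sign is that of $w$. After the shift both loop variables are at least $t\eta$. The increase of $s_k$ is at most $\eta^2(t^2/(v+|w|)+O(\sqrt{\epsilon'}))$. So Theorem \ref{comp} gives \eqref{lower}.
\end{proof}

\section{Rarity of large block curvature}\label{raresec}
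Let $\mg_s$ be the set of Gibbs measures invariant under $s\zz^4$. A \emph{mirror} is a reflection $x_i\mapsto-x_i$ or $x_i\leftrightarrow x_j$. The ten mirrors generate $\mw$.

\subsection{Reflection positivity}
We do not know that any one Gibbs measure is reflection positive for all mirrors. We therefore pass through the pressure, in the spirit of \cite{bk}. Let $w$ be a bounded local function, and let $\mathcal P(t)$ be the pressure, per cell of $s\zz^4$, after adding $t\sum_{x\in s\zz^4}w\circ\tau_x$ to the exponent. The correspondence between tangent functionals and Gibbs measures \cite[Chapter 16]{georgii} says that $\mathcal P$ is convex and that its one-sided derivatives at $0$ are the extreme values of $\mu(w)$ over $\mu\in\mg_s$.

\begin{lmm}\label{rp}
Let $\theta$ be a mirror. Let $u$ be a bounded real function of the edges that lie on one side of the mirror plane and within distance $s/10$ of the origin. Put $w=u\cdot(u\circ\theta)$. Then
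\[
\sup_{\mu\in\mg_s}\mu(-w)\le\sup_{\mu\in\mg_s}\mu(w).
\]
\end{lmm}

\begin{proof}
It suffices to show that $\mathcal P(-t)\le\mathcal P(t)$ for $t>0$. Compute the pressure in a volume that is periodic in the direction normal to the mirror and has free boundary in the other directions. For $x_1\leftrightarrow x_2$, take $\{|x_1+x_2|,|x_3|,|x_4|\le n\}$ modulo $(n,-n,0,0)$, with $n$ a multiple of $s$.

The translates of the mirror plane by $s\zz^4$ are then arranged in a cycle, and each opposite pair cuts the volume into two halves. The measure is reflection positive for each such cut. Indeed, the only plaquettes that can be cut are split along a diagonal into two paths with holonomies $g$ and $g'$, and $\exp(\beta\operatorname{Re}\operatorname{Tr}g^*g')$ is a positive definite kernel.

Give each plane its own sign, and attach the coefficient $\pm t$ to the translates of $w$ centered on it. Choose a pattern of signs with maximal partition function. For an opposite pair of planes, expand their exponential factors and apply the Cauchy--Schwarz inequality, as in \cite{fils}. The partition function is at most the geometric mean of those of the two reflected patterns, in which both cutting planes get a plus sign. So both reflected patterns are maximal too. Cutting just past the end of a longest run of plus signs lengthens that run. Hence the pattern of all plus signs is maximal.
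\end{proof}

\subsection{Symmetric curvature}
The group $\mw$ acts on $\Lambda^2\rr^4\otimes\fg$ through the first factor, and $G$ acts by conjugation on the second.

\begin{lmm}\label{alg}
If $F\in\Lambda^2\rr^4\otimes\fg$ is nonzero, then there is a mirror $\theta$ such that $\theta F$ is not conjugate to $F$.
\end{lmm}

\begin{proof}
Suppose not. Then the Gram matrix of the six components $F_{ij}$ is $\mw$-invariant. Sign changes make it diagonal, and permutations make it scalar. So the components are linearly independent. This is impossible for $SU(2)$.

For $SU(3)$, let $g_i$ implement the $i$th sign change. A noncentral element has a centralizer of dimension at most $4$, so only central elements fix $F$. Thus $g_i^2$ and all commutators of the $g_i$ are central. Multiplying by cube roots of unity, we may assume that $g_i^2=1$. If $g_ig_jg_i=\omega g_j$ with $\omega^3=1$, squaring gives $\omega=1$. So $g_1,\ldots,g_4$ are commuting involutions. They are distinct and nontrivial, since they act differently and nontrivially on $F$. But they can be diagonalized simultaneously, and $SU(3)$ has only three nontrivial diagonal involutions.
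\end{proof}

\subsection{The probability of the good event}
Let
\[
p_k=\sup_{\mu\in\mg_{b^k}}\max_p\pp(|U^k_p-1|>\eta),\qquad q_k=\sup_{\mu\in\mg_{500b^k}}\pp(\good_k^c).
\]

\begin{thm}\label{rare}
There is a constant $c_2>0$, independent of $\eta$, such that for small $\eta$, large $\beta$ and $0\le k\le\eta^3\beta$,
\[
p_k+q_k\le C(\eta)^{k+1}e^{-c_2\beta\eta^2}.
\]
\end{thm}

\begin{proof}
Call a unit cube bad if it contains a plaquette with $|U^0_p-1|>\eta$. On an even torus, if every cube is bad then the action is at least $\beta\eta^2/8$ per vertex. The partition function is at least $c\beta^{-16}$ per vertex, as is seen by restricting all edges to within $\beta^{-1/2}$ of $1$. By the chessboard estimate \cite{fils}, any $n$ given cubes are all bad with probability at most $\epsilon^n$, where $\epsilon=C\beta^{16}e^{-\beta\eta^2/8}$. So adding the number of bad cubes to the exponent raises the pressure by at most $2\epsilon$. By convexity, $p_0\le2\epsilon$. Also $q_0=0$.

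If $\mu\in\mg_{500b^k}$, the average of $(500b^{k-j})^4$ translates of $\mu$ belongs to $\mg_{b^j}$. By \eqref{kernel}, each event $|U^{j+1}_c-\overline{U^j}_c|>\eta$ has probability at most $e^{-\beta\eta^2/8}$. A union bound gives
\begin{equation}\label{qk}
q_k\le C(\eta)\sum_{j<k}b^{8(k-j)}\bigl(p_j+e^{-\beta\eta^2/8}\bigr).
\end{equation}

Now let $k\ge1$ and $x_*=(10,20,30,40)$. Let $F(U)\in\Lambda^2\rr^4\otimes\fg$ consist of the six plaquette holonomies based at $x_*$, projected orthogonally onto $\fg$ and divided by $\eta$. If $\good_k$ holds and one of these plaquettes of $U^k$ is farther than $\eta$ from $1$, then $\frac12\le|F(U^k)|\le3D$.

Let $\dist$ denote the distance between conjugacy classes. By Lemma \ref{alg} and compactness, there is a constant $\delta>0$ such that every $F_0$ in this shell has a mirror $\theta$ with $\dist(\theta F_0,F_0)\ge10\delta$. Let $S$ be the event that
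\[
\dist\bigl(F(\theta U^k),\theta F(U^k)\bigr)\le\delta\quad\text{for every mirror }\theta .
\]
To control $S$, transport the plaquettes at $\theta x_*$ to $x_*$ along one fixed path. Each of them, followed by the inverse of the plaquette at $x_*$ with the same orientation, forms a balanced loop. If $W^k_\gamma\le\delta\eta/3$ for these sixty loops, then $S$ holds. By \eqref{upper}, for all $\mu\in\mg_{500b^k}$,
\[
\pp(S^c)\le\sigma:=q_k+60e^{-c\beta\eta^2},
\]
where $c$ does not depend on $\eta$.

For $F_0$ and $\theta$ as above, put
\[
u(U)=1_{\{\dist(F(U),F_0)\le2\delta\}}-1_{\{\dist(F(U),\theta F_0)\le2\delta\}},\qquad \Xi=u(U^k)\,u(\theta U^k).
\]
On $S$ we cannot have $\Xi=1$, since that would give $\dist(\theta F_0,F_0)\le5\delta$. So $\ee\Xi\le\pp(\Xi=1)\le\sigma$ for all these measures. The two factors of $\Xi$ use disjoint auxiliary randomness. Hence $\ee(\Xi\mid U^0)=\tilde u\cdot(\tilde u\circ\theta)$, where $\tilde u=\ee(u(U^k)\mid U^0)$ is supported on one side of the mirror. Lemma \ref{rp} gives $-\ee\Xi\le\sigma$, and therefore $\pp(\Xi=-1)\le2\sigma$.

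If $S$ holds and $\dist(F(U^k),F_0)\le\delta$, then $\Xi=-1$. So
\[
\pp(\dist(F(U^k),F_0)\le\delta)\le3\sigma.
\]
Covering the shell by finitely many such balls gives $p_k\le C(q_k+e^{-c\beta\eta^2})$. Together with \eqref{qk}, this proves the theorem by induction.
\end{proof}

\section{Proof of the main result}\label{proofsec}
Let $\gamma$ be the balanced loop formed by the $(1,2)$-plaquette at the origin and its translate by $e_3$. For $Q\in\mathcal K$, put $w_Q(y)=\ip{\ell_\gamma,Q^{-1}\ell_{\gamma+y}}$.

\begin{lmm}\label{long}
There are a constant $c_3>0$ and a finite set of points $y$ with $|y|\ge10$ such that, for every $Q\in\mathcal K$, one of these points satisfies $|w_Q(y)|\ge c_3$.
\end{lmm}

\begin{proof}
By ellipticity, the Fourier transform of $w_Q$ is comparable near the origin to
\[
\omega_3^2(\omega_1^2+\omega_2^2)/|\omega|^2 .
\]
Suppose that it is a trigonometric polynomial. Then its quadratic Taylor term is a nonnegative quadratic form that vanishes on the hyperplane $\omega_3=0$ and on the $\omega_3$-axis. Such a form is zero. This contradicts the behavior along the direction $(1,0,1,0)$. So $w_Q$ has infinite support. Each $w_Q(y)$ is continuous in $Q$ by dominated convergence, and $\mathcal K$ is compact.
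\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The numbers $v=w_Q(0)$ are bounded above and below on $\mathcal K$. Choose $t>0$, and then $\epsilon>0$, so that for all these $v$,
\[
\frac{t^2}{v}\le\frac{c_2}{4},\qquad\frac{t^2}{v}-\frac{t^2}{v+c_3}\ge4\epsilon .
\]
Fix $\eta$ small enough for Theorem \ref{rare}, and for Lemma \ref{gauss} with every translate from Lemma \ref{long}. Let $k=\lfloor c_4\beta\rfloor$, where $c_4\le\eta^3$ is so small that $q_k\le e^{-c_2\beta\eta^2/2}$ for large $\beta$. Take $v$ and $y$ corresponding to $Q_k$, and put
\[
E=\{W^k_\gamma\ge t\eta\},\qquad E'=\{W^k_{\gamma+y}\ge t\eta\}.
\]
By \eqref{upper}, the bound on $q_k$ and $\beta_k\le2\beta$,
\[
\pp(E)=\pp(E')\le2\exp\Bigl(-\beta_k\eta^2\Bigl(\frac{t^2}{2v}-\epsilon\Bigr)\Bigr).
\]
By \eqref{lower},
\[
\pp(E\cap E')\ge\exp\Bigl(-\beta_k\eta^2\Bigl(\frac{t^2}{v}-3\epsilon\Bigr)\Bigr).
\]
Thus $\pp(E)\pp(E')\le4e^{-\epsilon\beta_k\eta^2}\pp(E\cap E')$. Since $\eta$ is small, for large $\beta$ we get
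\[
\pp(E\cap E')-\pp(E)\pp(E')\ge\tfrac12e^{-c_2\beta\eta^2/2}\ge e^{-\beta}.
\]
Let $L=b^k$ and $f=\pp(E\mid U^0)$. This function is gauge invariant and depends only on the edges of $[-2L,2L]^4$. Its translate by $Ly$ is $\pp(E'\mid U^0)$. Given $U^0$, the events $E$ and $E'$ are independent. So the left side of the last display is the covariance of $f$ and this translate. Since $|Ly|\ge10L$ and $L\ge e^{c\beta}$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ac} A. Adhikari and S. Cao. Correlation decay for finite lattice gauge theories at weak coupling. arXiv:2202.10375.
\bibitem{b84} T. Balaban. Propagators and renormalization transformations for lattice gauge theories. I. \emph{Comm. Math. Phys.} 95 (1984), 17--40.
\bibitem{b85} T. Balaban. Averaging operations for lattice gauge theories. \emph{Comm. Math. Phys.} 98 (1985), 17--51.
\bibitem{b87} T. Balaban. Renormalization group approach to lattice gauge field theories. I. \emph{Comm. Math. Phys.} 109 (1987), 249--301.
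\bibitem{b89} T. Balaban. Large field renormalization. II. \emph{Comm. Math. Phys.} 122 (1989), 355--392.
\bibitem{bw} T. L. Bell and K. G. Wilson. Finite-lattice approximations to renormalization groups. \emph{Phys. Rev. B} 11 (1975), 3431--3444.
\bibitem{bk} M. Biskup and R. Koteck\'y. Forbidden gap argument for phase transitions proved by means of chessboard estimates. \emph{Comm. Math. Phys.} 264 (2006), 631--656.
\bibitem{cao} S. Cao. Wilson loop expectations in lattice gauge theories with finite gauge groups. \emph{Comm. Math. Phys.} 380 (2020), 1439--1505.
\bibitem{ch16} S. Chatterjee. The leading term of the Yang--Mills free energy. \emph{J. Funct. Anal.} 271 (2016), 2944--3005.
\bibitem{ch18} S. Chatterjee. Yang--Mills for probabilists. arXiv:1803.01950.
\bibitem{ch20} S. Chatterjee. Wilson loops in Ising lattice gauge theory. \emph{Comm. Math. Phys.} 377 (2020), 307--340.
\bibitem{flv} M. P. Forsstr\"om, J. Lenells and F. Viklund. Wilson loops in finite Abelian lattice gauge theories. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022), 2129--2164.
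\bibitem{fils} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978), 1--34.
\bibitem{fs} J. Fr\"ohlich and T. Spencer. Massless phases and symmetry restoration in Abelian gauge theories and spin systems. \emph{Comm. Math. Phys.} 83 (1982), 411--454.
\bibitem{georgii} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. Second edition, de Gruyter, 2011.
\bibitem{guth} A. H. Guth. Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory. \emph{Phys. Rev. D} 21 (1980), 2291--2307.
\bibitem{ledoux} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
\bibitem{os} K. Osterwalder and E. Seiler. Gauge field theories on a lattice. \emph{Ann. Physics} 110 (1978), 440--471.
\bibitem{szz} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023), 805--851.
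\end{thebibliography}

\end{document}
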